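\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{exple}{Example}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Bi-Lipschitz rigidity for doubling subsets of Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study bi-Lipschitz embeddings of doubling subsets of Banach spaces. To any countable family of finite metric spaces we attach one $12$-doubling space. It embeds into every infinite-dimensional Banach space which contains the family with bounded distortion, and for superreflexive targets the converse holds. It follows that every separable Banach space $X$ has a compact doubling subset which embeds into a superreflexive space $Y$ only if $X$ is crudely finitely representable in $Y$. In particular, for $1<p<2$, the space $L_p$ has a doubling subset which does not embed into Hilbert space. When the target is not superreflexive, the finite subsets of our spaces always embed with bounded distortion.
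\end{abstract}

\maketitle

\section{Introduction}

A metric space $(M,\rho)$ is called {\sl $\lambda$-doubling} if each of its subsets of finite diameter $R$ is the union of $\lambda$ sets of diameter at most $R/2$, and {\sl doubling} if this holds for some $\lambda$. Given a real Banach space $Y$, the {\sl distortion} $c_Y(M)$ is the infimum of the numbers $D$ for which some map $F:M\to Y$ satisfies
\begin{equation}\label{bilip}
\rho(u,u')\le \|F(u)-F(u')\|\le D\rho(u,u'),\qquad u,u'\in M.
\end{equation}
We say that $M$ {\sl embeds} into $Y$ when $c_Y(M)$ is finite.

The doubling condition is the usual metric substitute for finite dimension. Since finite-dimensional subspaces are isomorphic to Euclidean spaces, it is natural to ask which Banach spaces have all their doubling subsets embeddable into Hilbert space. By Assouad's theorem \cite{Assouad}, there is no obstruction once $\rho$ is replaced by $\rho^\theta$ with $0<\theta<1$. For $\theta=1$, the Heisenberg group \cite{Semmes} and the Laakso graphs \cite{Laakso,LP} are counterexamples, and the latter lie in $L_1$. Counterexamples in $L_p$ with $p>2$ were found by Lafforgue and Naor \cite{LN} and by Bartal, Gottlieb and Neiman \cite{BGN}; see also \cite{BSS,NY2}.

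These examples say nothing about $L_p$ with $1<p<2$. Indeed, the inequalities which keep them out of Hilbert space also hold in these spaces, whose modulus of convexity is quadratic. To our knowledge, it was unknown whether every doubling subset of $L_p$ embeds into Hilbert space in this range. For $n$-point doubling sets, the available upper bound on the distortion is $O(\sqrt{\log n})$, see \cite{GKL,CNR}.

We give a negative answer, and the reason is a general one: as far as superreflexive targets are concerned, doubling sets are as complicated as arbitrary sets. Recall that $Y$ is {\sl superreflexive} if it has an equivalent uniformly convex norm. Recall also that $X$ is {\sl crudely finitely representable} in $Y$ if, for some $C$, each finite-dimensional subspace of $X$ is $C$-isomorphic to a subspace of $Y$. We show that every separable infinite-dimensional Banach space $X$ contains a compact set $K_X$, with an absolute doubling constant, which embeds into a superreflexive space $Y$ only if $X$ is crudely finitely representable in $Y$. This is the conclusion of Ribe's theorem \cite{Ribe}, obtained from one doubling set. Thus $X$ is isomorphic to a Hilbert space as soon as its doubling subsets embed into one. Likewise, all doubling subsets of $L_p$ embed into $L_q$ if and only if $L_p$ embeds linearly into $L_q$. The new cases are $1<p<q$ with $p\ne2$.

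A second application concerns Markov convexity. Lee, Naor and Peres \cite{LNP} proved that a tree embeds into Hilbert space exactly when it is Markov $2$-convex. For doubling spaces, Li \cite{Li} showed that the Heisenberg group is Markov $4$-convex and no better. We obtain a doubling space which is Markov $2$-convex and embeds into no superreflexive space.

The spaces we use are unions of flat sheets lying over colored strips of the plane. The main tool is a choice of point at which one partial derivative is nearly maximal, and the other one is nearly maximal subject to this. Both ideas come from the recent counterexample \cite{OpenAI} to the problem of Lang and Plaut \cite{LP}, a doubling subset of Hilbert space which embeds into no finite-dimensional space. We describe that preprint from memory and use none of its statements. There, the colors are orthonormal vectors and one concludes by a packing argument in finite dimension. Here, the colors form an arbitrary metric space, which we recover with no loss of distortion inside any uniformly convex target. We also prove a converse for the other targets, so that the Banach spaces containing the finite subsets of our spaces with bounded distortion are completely determined. The results are qualitative, and we do not estimate the growth of the distortion with the number of points.

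Section~\ref{strips} defines the spaces. Sections~\ref{doubling} and~\ref{convexity} collect the tools, namely the metric estimates and the consequences of uniform convexity. Section~\ref{rigidity} contains the main theorem and its applications, and Section~\ref{nonsuper} treats non-superreflexive targets. Two standard lemmas are proved in the Appendix.

\section{Strip spaces}\label{strips}

Let $\cF$ be a nonempty countable family of finite metric spaces, each with at least two points, and put $c_Y(\cF)=\sup_{S\in\cF}c_Y(S)$. We rescale every member of $\cF$ to have diameter $1$.

Choose a sequence $(S_j,b_j)_{j\ge1}$ in which each element of $\cF\times\{1,2,\dots\}$ occurs infinitely often. We call $j$ a {\sl level} and the points of $S_j$ its {\sl colors}. Let $d_j$ be the metric of $S_j$ and $N_j$ its cardinality, and label the colors by $\Z/N_j\Z$. Let $m_j$ be an integer such that distinct colors are at distance at least $1/m_j$. We add a point $*$ at distance $1$ from all the colors and write $S_j^*=S_j\cup\{*\}$.

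Starting from $r_1=1$, we define three lengths at each level by
$$
\tau_j=\frac{r_j}{m_j},\qquad \ell_j=(b_j+2)r_j,\qquad \ell_{j+1}=2^{-j-5}\tau_j .
$$
Then $\ell_j$ is an integer multiple of $\tau_j$, and $\tau_j$ is an integer multiple of $\ell_{j+1}$. Moreover,
\begin{equation}\label{tail}
\sum_{i>j}r_i\le 2^{-j-5}\tau_j\le\frac{\tau_j}{64}.
\end{equation}
The {\sl horizontal} and {\sl vertical strips} of level $j$ are the open sets
$$
H_{j,k}=\R\times\big(2kr_j,(2k+1)r_j\big),\qquad V_{j,k}=\big(k\ell_j+r_j,(k+1)\ell_j-r_j\big)\times\R,\qquad k\in\Z .
$$
Both receive the color with label $k \bmod N_j$. Note that $V_{j,k}$ has width $b_jr_j$, and that two distinct parallel strips of level $j$ are at distance at least $r_j$.

An {\sl offset} is a sequence $w=(w_j)_{j\ge1}$ with $w_j\in S_j^*$ and $w_j=*$ for all large $j$. Let $U_w$ be the open set of those $z\in(0,1)^2$ which, for each $j$ with $w_j\neq *$, lie in a strip of level $j$ and color $w_j$. The plane carries the supremum norm, denoted by $|\cdot|$.

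\begin{defi}
The {\sl strip space} of $\cF$ is the set $M=M_\cF=\{(z,w):z\in U_w\}$ with the metric
$$
\rho\big((z,w),(z',w')\big)=\max\big\{|z-z'|,\rho_0(w,w')\big\},\qquad \rho_0(w,w')=\max_j\, r_jd_j(w_j,w'_j).
$$
\end{defi}

Three families will be of interest.

\begin{exple}\label{excube}
Let $1<p<2$ and let $\cF$ consist of the cubes $\{0,1\}^k\subset\ell_p^k$, $k\ge1$. By Enflo's inequality \cite{Enflo}, the $k$th cube has Euclidean distortion $k^{1/p-1/2}$. Hence $c_{\ell_p}(\cF)=1$ and $c_{\ell_2}(\cF)=\infty$.
\end{exple}

\begin{exple}\label{exBanach}
For a separable Banach space $Z$, let $\cF(Z)$ consist of the finite subsets, with at least two points, of a countable dense subset of $Z$. If $c_Y(\cF(Z))<\infty$, then all finite subsets of $Z$ embed into $Y$ with bounded distortion. By the linearization theorem behind Ribe's result, this holds if and only if $Z$ is crudely finitely representable in $Y$; see \cite{Ribe,HM,BL}.
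\end{exple}

\begin{exple}\label{exsnow}
Let $\cF$ consist of the members of $\cF(c_0)$ with the metric $\|x-y\|^{1/2}$. If $c_Y(\cF)<\infty$, then $(c_0,\|\cdot\|^{1/2})$ embeds into an ultrapower of $Y$. Kalton \cite{Kalton} proved that $c_0$ is not uniformly homeomorphic to a subset of a reflexive space. Hence $c_Y(\cF)=\infty$ for every superreflexive $Y$.
\end{exple}

\section{Doubling constant and embeddings}\label{doubling}

Let $w\neq w'$ be two offsets and let $j$ be the first level at which they differ. By \eqref{tail},
\begin{equation}\label{first}
\rho_0(w,w')=r_jd_j(w_j,w'_j)\ge\tau_j .
\end{equation}
Set $\pi(w)=\sum_{i:\,w_i\ne*}r_i$. Using \eqref{tail} again, we get
\begin{equation}\label{pi}
|\pi(w)-\pi(w')|\le2\rho_0(w,w'),\qquad |\pi(w)-\pi(w')|\ge\tfrac12\rho_0(w,w')\ \text{ if }*\in\{w_j,w_j'\}.
\end{equation}

Although the number of colors is unbounded, only two of them are available near any given point at any given level. This gives the doubling property.

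\begin{prop}\label{propdoubling}
The space $M$ is $12$-doubling.
\end{prop}

\begin{proof}
Let $A\subset M$ have diameter $R>0$. Its projection on the plane is covered by four squares of side $R/2$. At a level with $\tau_j>R$, the value of $w_j$ is constant on $A$. A level with $r_j\le R/2$ contributes at most $R/2$ to any distance. The remaining levels satisfy $\tau_j\le R<2r_j$, and there is at most one of them because $2r_{j+1}\le\tau_j$. At that level, each of the four squares has side less than $r_j$, so it meets at most one horizontal strip and one vertical strip. Hence $w_j$ takes at most three values above each square. Splitting $A$ according to the square and to this value gives at most $12$ sets of diameter at most $R/2$.
\end{proof}

The next lemma provides a few extra coordinates inside a Banach space. Direct sums carry the maximum norm.

\begin{lemma}\label{Mazur}
Let $Z$ be an infinite-dimensional Banach space, $Z_0\subset Z$ a finite-dimensional subspace and $k\ge1$. Then $\ell_\infty^k\oplus Z_0$ is $3(k+1)$-isomorphic to a subspace of $Z$.
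\end{lemma}

\begin{proof}
See the Appendix.
\end{proof}

Let $X$ be an infinite-dimensional Banach space. Take an Auerbach basis of a four-dimensional subspace, extend its coordinate functionals to $X$ with norm one, and let $X_0$ be their common kernel. Then $X$ is isomorphic to $\ell_\infty^4\oplus X_0$ with absolute constants. By Lemma~\ref{Mazur}, $X$ is crudely finitely representable in $X_0$.

\begin{prop}\label{propembed}
If $c_X(\cF)<\infty$, then $M$ embeds into $X$. If $c_{X_0}(\cF)=1$, then $c_X(M)$ is bounded by an absolute constant.
\end{prop}

\begin{proof}
We have $c_{X_0}(\cF)<D$ for some finite $D$, and we take $D=2$ in the second case. Choose maps $\iota_j:S_j\to X_0$ satisfying \eqref{bilip} with $0\in\iota_j(S_j)$, and put $\iota_j(*)=0$. Each $\iota_j$ is then $D$-Lipschitz on $S_j^*$. Let $j_0\ge0$ be the least integer with $D\le2^{j_0+5}$. Let $\kappa(w)$ be an integer which depends only on $(w_1,\dots,w_{j_0})$ and determines this finite sequence; we take $\kappa=0$ if $j_0=0$. Define
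$$
\Psi(z,w)=\Big(z,\ \pi(w),\ \kappa(w),\ \sum_j r_j\iota_j(w_j)\Big)\in\ell_\infty^4\oplus X_0 .
$$
Let $j$ be the first level at which $w$ and $w'$ differ, and write $\rho_0=\rho_0(w,w')$. By \eqref{tail} and \eqref{first}, the last component changes by at most $2D\rho_0$. The function $\kappa$ is bounded, and it changes only when $j\le j_0$, in which case $\rho_0\ge\tau_{j_0}$. With \eqref{pi}, this shows that $\Psi$ is Lipschitz.

For the lower bound, if $j\le j_0$ then $\kappa$ changes by at least $1\ge\rho_0$. If $*\in\{w_j,w'_j\}$, we use \eqref{pi}. Otherwise the last component changes by at least
$$
\rho_0-D\sum_{i>j}r_i\ge\rho_0-2^{j_0-j}\tau_j\ge\rho_0/2 .
$$
When $D=2$ we have $j_0=0$, and all the constants are absolute.
\end{proof}

\section{Uniform convexity and partial derivatives}\label{convexity}

In this section $Y$ is uniformly convex and $F:M\to Y$ satisfies \eqref{bilip}. We need the following form of uniform convexity: a random vector whose norm barely exceeds the norm of its mean is nearly constant.

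\begin{lemma}\label{concentration}
For each $\eps\in(0,1)$ there is $\eta(\eps)>0$, depending only on $\eps$, $D$ and $Y$, with the following property. Let $v\in Y$ with $1\le\|v\|\le D$, and let $\xi$ be a strongly measurable random vector with $\|\xi\|\le D$. If
$$
\|\E\xi-v\|\le\eta(\eps)\qquad\text{and}\qquad\E\big(\|\xi\|-\|v\|\big)_+\le\eta(\eps),
$$
then $\E\|\xi-v\|\le\eps$.
\end{lemma}

\begin{proof}
See the Appendix.
\end{proof}

For an offset $w$, let $F_w(z)=F(z,w)$, which is a Lipschitz map on the open set $U_w$. Since $Y$ is reflexive, it has the Radon--Nikod\'ym property. Therefore $F_w$ is Fr\'echet differentiable almost everywhere, and along almost every segment parallel to an axis it is the integral of the corresponding partial derivative; see \cite[Chapters 5 and 6]{BL}. Let
$$
\Gamma=\Big\{\big(\|\partial_1F_w(z)\|,\|\partial_2F_w(z)\|\big):\ w\text{ is an offset and }F_w\text{ is Fr\'echet differentiable at }z\in U_w\Big\}.
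$$
By \eqref{bilip}, $\Gamma$ is a nonempty subset of $[1,D]^2$. For $\delta>0$ we put
\begin{equation}\label{AB}
A=\sup_{(t_1,t_2)\in\Gamma}t_1,\qquad B(\delta)=\sup\{t_2:(t_1,t_2)\in\Gamma,\ t_1\ge A-\delta\},\qquad B=\inf_{\delta>0}B(\delta).
\end{equation}
For every $\eta>0$, the set $\Gamma$ contains a pair with $t_1\ge A-\eta$ and $t_2\ge B-\eta$.

We also record an elementary bound. If $G$ is Lipschitz on a rectangle whose side in direction $i$ has length $W$, then integration along that direction gives
\begin{equation}\label{mean}
\|\E\,\partial_iG\|\le\frac{2\sup\|G\|}{W},
\end{equation}
where $\E$ denotes the average over the rectangle.

\section{Rigidity and finite representability}\label{rigidity}

We can now state the main result.

\begin{theorem}\label{main}
For every uniformly convex Banach space $Y$,
$$
c_Y(\cF)\le c_Y(M_\cF).
$$
\end{theorem}

The proof finds a place where passing to the sheet of color $s$ translates $F$ by an almost constant vector. These vectors can then be compared two at a time, at the crossings of the strips. The order in which the constants are chosen is essential: the vertical tolerance is fixed first, then the width of the vertical strips, and then the horizontal tolerance.

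\begin{proof}
Let $F:M\to Y$ satisfy \eqref{bilip}. Fix $(S,d)\in\cF$ with $N$ points, and fix $\eps\in(0,1)$. We shall construct $\phi:S\to Y$ such that
\begin{equation}\label{goal}
d(s,s')-\eps\le\|\phi(s)-\phi(s')\|\le Dd(s,s')+\eps,\qquad s,s'\in S.
\end{equation}
Since $S$ is finite and $\eps$ is arbitrary, this gives $c_Y(S)\le D$.

\medskip
{\bf Step 1.} Put $\eps_2=\eps/(4N^2)$ and $\eta_2=\eta(\eps_2)$. Choose $\delta>0$, and then a positive integer $b$, such that
\begin{equation}\label{choiceb}
B(\delta)\le B+\frac{\eta_2}{4},\qquad\frac{4D}{b}\le\frac{\delta\eta_2}{4D}.
\end{equation}
Next put
$$
\eps_1=\frac{\eps}{2N^2(b+2)},\qquad\eta_1=\min\Big\{\eta(\eps_1),\frac{\eta_2}{4},\frac{\delta\eta_2}{4D}\Big\},
$$
and choose an integer $n\ge4D/\eta_1$. Finally, choose an offset $w$ and a point $z_0\in U_w$ of Fr\'echet differentiability of $F_w$ at which the vectors $v_i=\partial_iF_w(z_0)$ satisfy
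\begin{equation}\label{extremal}
\|v_1\|\ge A-\eta_1,\qquad\|v_2\|\ge B-\eta_1 .
\end{equation}
Let $L$ be the affine map tangent to $F_w$ at $z_0$.

\medskip
{\bf Step 2.} There are infinitely many levels $j$ with $(S_j,b_j)=(S,b)$. At such a level, write $r=r_j$. The coloring is periodic, and the plane is tiled by translates of the rectangle $[0,N(b+2)r]\times[0,2Nr]$, which we call {\sl cells}. Each cell is crossed by exactly one horizontal strip and one vertical strip of each color.

Let $Q$ be a block of $n\times n$ cells containing $z_0$. Its diameter is a fixed multiple of $r$. So we can take $j$ large enough to have $w_j=*$, $Q\subset U_w$ and
$$
\|F_w-L\|\le r\quad\text{on }Q.
$$
For $s\in S$, let $w^s$ be the offset obtained from $w$ by setting $w_j=s$. Let $H_s$ and $V_s$ be the parts of $Q$ covered by the horizontal and by the vertical strips of level $j$ and color $s$. Both sets are contained in $U_{w^s}$. On their union we define $G_s=F_{w^s}-L$. Since $\rho_0(w,w^s)=r$, we have
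\begin{equation}\label{bounded}
\|G_s\|\le Dr+r\le2Dr,\qquad\partial_iG_s=\partial_iF_{w^s}-v_i .
\end{equation}

\medskip
{\bf Step 3.} Let us bound the derivative of $G_s$ along the strips. We write $\E_{H_s}$ and $\E_{V_s}$ for the averages over these sets.

The set $H_s$ is a disjoint union of rectangles of width at least $nr$. By \eqref{mean} and \eqref{bounded},
$$
\|\E_{H_s}\partial_1F_{w^s}-v_1\|\le4D/n\le\eta_1 .
$$
Moreover, $\|\partial_1F_{w^s}\|\le A\le\|v_1\|+\eta_1$ almost everywhere. Lemma~\ref{concentration} gives
\begin{equation}\label{horizontal}
\E_{H_s}\|\partial_1G_s\|\le\eps_1 .
\end{equation}

The set $V_s$ is a disjoint union of rectangles of width $br$ and height at least $nr$. Hence
\begin{equation}\label{vertmeans}
\|\E_{V_s}\partial_1F_{w^s}-v_1\|\le4D/b,\qquad\|\E_{V_s}\partial_2F_{w^s}-v_2\|\le4D/n\le\eta_2 .
\end{equation}
The function $A-\|\partial_1F_{w^s}\|$ is nonnegative almost everywhere. By \eqref{choiceb}, \eqref{extremal} and \eqref{vertmeans}, its average over $V_s$ is at most
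$$
A-\|v_1\|+\frac{4D}{b}\le\eta_1+\frac{4D}{b}\le\frac{\delta\eta_2}{2D}.
$$
By Markov's inequality, $\|\partial_1F_{w^s}\|\ge A-\delta$ outside a proportion $\eta_2/(2D)$ of $V_s$. Almost everywhere off this exceptional set, \eqref{AB}, \eqref{choiceb} and \eqref{extremal} give
$$
\|\partial_2F_{w^s}\|\le B(\delta)\le B+\eta_2/4\le\|v_2\|+\eta_2/2 .
$$
On the exceptional set we use the bound $D$. We obtain $\E_{V_s}(\|\partial_2F_{w^s}\|-\|v_2\|)_+\le\eta_2$. With \eqref{vertmeans}, Lemma~\ref{concentration} now yields
\begin{equation}\label{vertical}
\E_{V_s}\|\partial_2G_s\|\le\eps_2 .
\end{equation}

\medskip
{\bf Step 4.} Choose a cell of $Q$ uniformly at random. For each $s\in S$, choose uniformly a horizontal segment $h_s\subset H_s$ and a vertical segment $k_s\subset V_s$ which cross this cell from side to side. By Fubini's theorem, \eqref{horizontal} and \eqref{vertical},
$$
\E\sum_{s\in S}\Big(\int_{h_s}\|\partial_1G_s\|+\int_{k_s}\|\partial_2G_s\|\Big)\le N\big(N(b+2)r\eps_1+2Nr\eps_2\big)=\eps r .
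$$
We can therefore fix the segments so that the oscillations of $G_s$ on $h_s$ and on $k_s$, summed over all $s$, total at most $\eps r$. Let $z_{s,s'}$ be the common point of $h_s$ and $k_{s'}$, and define
$$
\phi(s)=r^{-1}G_s(z_{s,s}).
$$

Let $s\ne s'$ and $z=z_{s,s'}$. The points $z$ and $z_{s,s}$ lie on $h_s$, while $z$ and $z_{s',s'}$ lie on $k_{s'}$. Consequently,
$$
\|G_s(z)-r\phi(s)\|+\|G_{s'}(z)-r\phi(s')\|\le\eps r .
$$
On the other hand, $(z,w^s)$ and $(z,w^{s'})$ are points of $M$ at distance $rd(s,s')$, and
$$
G_s(z)-G_{s'}(z)=F(z,w^s)-F(z,w^{s'}).
$$
So \eqref{goal} follows from \eqref{bilip}.
\end{proof}

It is enough to assume that the finite subsets of $M$ embed.

\begin{cor}\label{finite}
Let $Y$ be superreflexive. If the finite subsets of $M_\cF$ embed into $Y$ with bounded distortion, then $c_Y(\cF)<\infty$.
\end{cor}

\begin{proof}
After renorming, $Y$ is uniformly convex. The whole space $M_\cF$ embeds into an ultrapower of $Y$, which is also uniformly convex. We apply Theorem~\ref{main} to this ultrapower, and use that it is finitely representable in $Y$.
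\end{proof}

We deduce the doubling version of Ribe's theorem.

\begin{cor}\label{Ribe}
There is an absolute constant $\lambda$ such that every separable infinite-dimensional Banach space $X$ contains a compact $\lambda$-doubling set $K_X$ with the following property. For every superreflexive space $Y$, the finite subsets of $K_X$ embed into $Y$ with bounded distortion if and only if $X$ is crudely finitely representable in $Y$.
\end{cor}

\begin{proof}
Take $\cF=\cF(X_0)$, with $X_0$ as in Section~\ref{doubling}. By Proposition~\ref{propembed}, $M_\cF$ embeds into $X$ with an absolute distortion. Let $K_X$ be the closure of its image. By Proposition~\ref{propdoubling}, $K_X$ has an absolute doubling constant. It is bounded, hence compact.

If the finite subsets of $K_X$ embed into $Y$ with bounded distortion, then $X_0$ is crudely finitely representable in $Y$ by Corollary~\ref{finite} and Example~\ref{exBanach}. The same then holds for $X$. The converse is immediate.
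\end{proof}

A space which is crudely finitely representable in Hilbert space is isomorphic to a Hilbert space. Hence {\sl a separable infinite-dimensional Banach space $X$ is isomorphic to $\ell_2$ if and only if $K_X$ embeds into $\ell_2$}. For $X=\ell_p$ with $1<p<2$, the linearization theorem can be avoided: the strip space of Example~\ref{excube} already embeds into $\ell_p$ and not into $\ell_2$. More precisely, we have the following.

\begin{cor}\label{Lp}
Let $1\le p,q<\infty$. The compact doubling set $K_{\ell_p}\subset\ell_p$ embeds into $L_q$ if and only if
$$
q=1,\qquad\text{or}\qquad q=p,\qquad\text{or}\qquad p=2,\qquad\text{or}\qquad q<p<2 .
$$
\end{cor}

\begin{proof}
The case $q=1$ is contained in Theorem~\ref{converse} below. Let $q>1$. If $K_{\ell_p}$ embeds into $L_q$, then $\ell_p$ is crudely finitely representable in $L_q$. Since an ultrapower of $L_q$ is an $L_q$-space, $\ell_p$ is then isomorphic to a subspace of $L_q$. This happens exactly in the last three cases \cite[Section 6.4]{AK}, and in these cases $K_{\ell_p}$ obviously embeds.
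\end{proof}

\begin{rem}
For $p>2$, the doubling subset of $L_p$ constructed in \cite{LN} does not embed into $L_1$, by \cite{NY1}; see the introduction of \cite{NR}. Together with Corollary~\ref{Lp}, this shows for all $1\le p,q<\infty$ that every doubling subset of $L_p$ embeds into $L_q$ if and only if $L_p$ is isomorphic to a subspace of $L_q$.
\end{rem}

We turn to Markov convexity. For a Markov chain $(X_t)_{t\in\Z}$, let $\widetilde X_t(s)$ be a copy which agrees with it up to time $s$ and evolves independently afterwards. Following \cite{LNP}, a metric space is {\sl Markov $2$-convex} if there is $C$ such that, for every chain and every map $f$ from its states to the space,
\begin{equation}\label{Markov}
\sum_{k\ge0}\sum_{t\in\Z}4^{-k}\,\E\,\rho\big(f(X_t),f(\widetilde X_t(t-2^k))\big)^2\le C\sum_{t\in\Z}\E\,\rho\big(f(X_t),f(X_{t-1})\big)^2 .
\end{equation}

\begin{cor}
There is a $12$-doubling, Markov $2$-convex metric space which embeds into no superreflexive Banach space.
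\end{cor}

\begin{proof}
Take the family of Example~\ref{exsnow}. By Corollary~\ref{finite}, its strip space embeds into no superreflexive space.

Each $d_j^2$ is a metric on $S_j^*$, so $\Delta(w,w')=\sum_jr_j^2d_j(w_j,w'_j)^2$ is a metric on the offsets. By \eqref{tail} and \eqref{first}, $\rho^2$ is comparable to $\|z-z'\|_2^2+\Delta(w,w')$. The Euclidean plane satisfies \eqref{Markov} by \cite{LNP}. For $\Delta$, the triangle inequality along the two trajectories gives
$$
\E\,\Delta\big(f(X_t),f(\widetilde X_t(t-2^k))\big)\le2\sum_{t-2^k<s\le t}\E\,\Delta\big(f(X_s),f(X_{s-1})\big).
$$
Multiplying by $4^{-k}$ and summing over $t$ and $k$, we obtain \eqref{Markov} for $\sqrt\Delta$ with $C=4$. Adding the two inequalities completes the proof.
\end{proof}

\section{Non-superreflexive targets}\label{nonsuper}

Without superreflexivity, the situation is the opposite one: the family $\cF$ plays no role. As in the embeddings of Bourgain \cite{Bourgain} and of Johnson and Schechtman \cite{JS}, we use trees of vectors.

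Here a {\sl tree of height $J$} in $Y$ is a family of vectors $y_t$ in the unit ball, indexed by the words $t$ of length at most $J$ in the signs $+$ and $-$, such that for each word of length less than $J$,
\begin{equation}\label{tree}
y_{t\pm}=y_t\pm u_t,\qquad\tfrac14\le\|u_t\|\le1 .
\end{equation}
By a theorem of James \cite{James}, if $Y$ is not superreflexive, then for every $n$ there are $x_1,\dots,x_n$ in its unit ball and $f_1,\dots,f_n$ in the dual ball such that $f_i(x_k)=1/2$ for $i\le k$ and $f_i(x_k)=0$ for $i>k$. For $n=2^J$, the averages of the $x_k$ over dyadic blocks form a tree of height $J$. In $L_1$, the normalized indicators of the dyadic intervals form a tree of infinite height.

\begin{theorem}\label{converse}
For every family $\cF$, the space $M_\cF$ embeds into $L_1$. Its finite subsets embed into every non-superreflexive Banach space, with distortion bounded by an absolute constant.
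\end{theorem}

\begin{proof}
Let $Y$ contain a tree of height $J\le\infty$, and let $M_J$ be the set of $(z,w)\in M$ with $w_j=*$ for $j>J$. We shall embed $M_J$ into $\ell_\infty^3\oplus Y_0$ with distortion at most $64$, where $Y_0$ is the span of the tree. For $J=\infty$ this gives the first assertion. For finite $J$ it gives the second one, by Lemma~\ref{Mazur}.

\medskip
{\bf Step 1.} For $s\in S_j$ we define $\varphi_{j,s}:\R\to[0,r_j]$ on each interval $[k\ell_j,(k+1)\ell_j]$ by
$$
\varphi_{j,s}(x)=\min\{x-k\ell_j,\ (k+1)\ell_j-x,\ \theta\},\qquad\theta=\tau_j\lceil m_jd_j(s,s')\rceil,
$$
where $s'$ is the color of $V_{j,k}$. We also put $\varphi_{j,*}=0$. Note that
\begin{equation}\label{theta}
r_jd_j(s,s')\le\theta\le\min\{r_j,\,2r_jd_j(s,s')\},
\end{equation}
and that $\varphi_{j,s}(x)=\theta$ when $x$ is the first coordinate of a point of $V_{j,k}$. The right derivative $\varphi'_{j,s}$ takes the values $0$ and $\pm1$, and it is constant on each interval $[i\tau_j,(i+1)\tau_j)$.

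Let $e$ be an offset with $e_j=*$ for $j>J$. Let $t_0(x)$ be the empty word. The word $t_j(x)$ is obtained from $t_{j-1}(x)$ by appending the sign of $\varphi'_{j,e_j}(x)$, and by appending nothing when this derivative is zero. Define
$$
T_e(x)=x\,y_\emptyset+\sum_{j\le J}\varphi_{j,e_j}(x)\,u_{t_{j-1}(x)} .
$$
Because $\tau_{j-1}$ is a multiple of $\ell_j$, which is a multiple of $\tau_j$, the word $t_{j-1}$ is constant on each interval $[k\ell_j,(k+1)\ell_j)$. Since $\varphi_{j,e_j}$ vanishes at the ends of these intervals, $T_e$ is continuous and piecewise affine. By \eqref{tree} and induction, its right derivative at any point is a vector of the tree. Hence $T_e$ is $1$-Lipschitz.

To $(z,w)\in M_J$ we associate the offset $e$ with $e_j=w_j$ if $z$ lies in a horizontal strip of level $j$ and color $w_j$, and $e_j=*$ otherwise. Writing $x$ for the first coordinate of $z$, we set
$$
\Phi(z,w)=\big(z,\ \pi(w),\ T_e(x)\big).
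$$

\medskip
{\bf Step 2.} Let $(z,w)$ and $(z',w')$ be two points of $M_J$, with associated $x,e$ and $x',e'$. Let $j$ be a level with $|z-z'|<r_j$. We claim the following.
\begin{enumerate}
\item[(a)] If $w_j=w'_j$, then $\varphi_{j,e_j}$ and $\varphi_{j,e'_j}$ agree near $x$ and near $x'$.
\item[(b)] If $w_j$ and $w'_j$ are distinct colors, then, after exchanging the two points if necessary,
$$
r_jd_j(w_j,w'_j)\le\varphi_{j,e_j}(x')-\varphi_{j,e'_j}(x')\le2r_jd_j(w_j,w_j').
$$
\end{enumerate}
For (a), we may assume $e_j\ne e'_j$. Then one of $z,z'$ lies in no horizontal strip of color $w_j$, so it lies in a vertical strip $V_{j,k}$ of that color. Both $x$ and $x'$ are then interior to $[k\ell_j,(k+1)\ell_j]$, and on this interval $\varphi_{j,w_j}=0=\varphi_{j,*}$.

For (b), the points $z$ and $z'$ cannot lie in two distinct parallel strips of level $j$. So we may assume that $z$ lies in a horizontal strip of color $w_j$, and that $z'$ lies in a vertical strip of color $w'_j$ and in no horizontal strip of that color. Then $e_j=w_j$ and $e'_j=*$, and the claim follows from \eqref{theta}.

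\medskip
{\bf Step 3.} Let $R>0$ be the distance between the two points, and let $j$ be the first level such that $w_j\ne w'_j$ or $r_j\le R$. In both cases $\tau_j\le R$. By (a), the offsets $e$ and $e'$ give the same terms of index less than $j$ at $x$ and at $x'$, and the same word $t_{j-1}$. Hence, by \eqref{tail} and \eqref{tree},
\begin{equation}\label{difference}
\tfrac14\beta-\tfrac{R}{32}\le\|T_e(x')-T_{e'}(x')\|\le\beta+\tfrac{R}{32},\qquad\beta=|\varphi_{j,e_j}(x')-\varphi_{j,e'_j}(x')| .
\end{equation}
This remains true if the two points are exchanged.

If $r_j\le R$, then $\beta\le R$. If $r_j>R$, then $0<d_j(w_j,w'_j)<1$, so (b) applies and $\beta\le2R$. In both cases $\|T_e(x)-T_{e'}(x')\|\le4R$. With \eqref{pi}, this shows that $\Phi$ is $4$-Lipschitz.

For the lower bound, we may assume $|z-z'|<R/16$. Then $j$ is the first level at which $w$ and $w'$ differ, and $R=r_jd_j(w_j,w'_j)$. If $*\in\{w_j,w'_j\}$, then $\pi$ changes by at least $R/2$. Otherwise (b) gives $\beta\ge R$, and \eqref{difference} yields
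$$
\|T_e(x)-T_{e'}(x')\|\ge\tfrac R4-\tfrac R{32}-\tfrac R{16}\ge\tfrac R8 .
$$
Thus $\Phi$ changes by at least $R/16$ in every case.
\end{proof}

Combining Proposition~\ref{propembed}, Corollary~\ref{finite} and Theorem~\ref{converse}, we obtain the characterization announced in the introduction.

\begin{cor}
Let $Y$ be an infinite-dimensional Banach space. The finite subsets of $M_\cF$ embed into $Y$ with bounded distortion if and only if $Y$ is not superreflexive or $c_Y(\cF)<\infty$.
\end{cor}

In particular, superreflexivity cannot be dropped from Corollary~\ref{Ribe}. Whether other doubling sets detect finite representability in $L_1$, or in an arbitrary Banach space, is not decided here.

\section{Appendix}

\begin{proof}[Proof of Lemma~\ref{Mazur}]
Choose finitely many norm-one functionals on $Z$ such that the maximum of their absolute values is at least $\|x\|/2$ for every $x\in Z_0$. Their common kernel is infinite-dimensional, so it contains a $k$-dimensional subspace. Let $e_1,\dots,e_k$ be an Auerbach basis of this subspace. For $x\in Z_0$ and $e=\sum_ia_ie_i$, we have $\|x\|\le2\|x+e\|$, and therefore $\max_i|a_i|\le\|e\|\le3\|x+e\|$. Conversely, $\|x+e\|\le(k+1)\max\{\|x\|,\max_i|a_i|\}$.
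\end{proof}

\begin{proof}[Proof of Lemma~\ref{concentration}]
Let $\gamma>0$ be the value at $\eps/(2D)$ of the modulus of convexity of $Y$, and put $\eta=\eps\gamma/(6D)$. Let $f$ be a norm-one functional with $f(v)=\|v\|$. Set
$$
\mu=\max\{\|\xi\|,\|v\|\}\in[1,D],\qquad\zeta=2\mu-f(\xi+v)\ge0 .
$$
The hypotheses give $\E\mu\le\|v\|+\eta$ and $\E f(\xi)\ge\|v\|-\eta$, so $\E\zeta\le3\eta$.

The vectors $\xi/\mu$ and $v/\mu$ lie in the unit ball, and their midpoint has norm at least $1-\zeta/2$. If $\|\xi-v\|\ge\eps/2$, they are at distance at least $\eps/(2D)$, which forces $\zeta\ge2\gamma$. By Markov's inequality,
$$
\E\|\xi-v\|\le\frac\eps2+2D\cdot\frac{3\eta}{2\gamma}=\eps .\qedhere
$$
\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} F.~Albiac and N.~J. Kalton. {\em Topics in Banach Space Theory}. Springer, 2006.

\bibitem{Assouad} P.~Assouad. Plongements lipschitziens dans $\R^n$. {\em Bull. Soc. Math. France}, 111, 1983.

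\bibitem{BGN} Y.~Bartal, L.-A. Gottlieb and O.~Neiman. On the impossibility of dimension reduction for doubling subsets of $\ell_p$. {\em SIAM J. Discrete Math.}, 29, 2015.

\bibitem{BSS} F.~Baudier, K.~\'Swi\k{e}cicki and A.~Swift. No dimension reduction for doubling subsets of $\ell_q$ when $q>2$ revisited. {\em J. Math. Anal. Appl.}, 504, 2021.

\bibitem{BL} Y.~Benyamini and J.~Lindenstrauss. {\em Geometric Nonlinear Functional Analysis, Vol.~1}. Amer. Math. Soc., 2000.

\bibitem{Bourgain} J.~Bourgain. The metrical interpretation of superreflexivity in Banach spaces. {\em Israel J. Math.}, 56, 1986.

\bibitem{CNR} A.~Chang, A.~Naor and K.~Ren. Random zero sets with local growth guarantees. arXiv:2410.21931.

\bibitem{Enflo} P.~Enflo. On the nonexistence of uniform homeomorphisms between $L_p$-spaces. {\em Ark. Mat.}, 8, 1969.

\bibitem{GKL} A.~Gupta, R.~Krauthgamer and J.~R. Lee. Bounded geometries, fractals, and low-distortion embeddings. In {\em Proc. 44th FOCS}, 2003.

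\bibitem{HM} S.~Heinrich and P.~Mankiewicz. Applications of ultrapowers to the uniform and Lipschitz classification of Banach spaces. {\em Studia Math.}, 73, 1982.

\bibitem{James} R.~C. James. Some self-dual properties of normed linear spaces. In {\em Symposium on Infinite-Dimensional Topology}, Ann. of Math. Studies 69, 1972.

\bibitem{JS} W.~B. Johnson and G.~Schechtman. Diamond graphs and super-reflexivity. {\em J. Topol. Anal.}, 1, 2009.

\bibitem{Kalton} N.~J. Kalton. Coarse and uniform embeddings into reflexive spaces. {\em Q. J. Math.}, 58, 2007.

\bibitem{Laakso} T.~J. Laakso. Plane with $A_\infty$-weighted metric not bilipschitz embeddable to $\R^n$. {\em Bull. London Math. Soc.}, 34, 2002.

\bibitem{LN} V.~Lafforgue and A.~Naor. A doubling subset of $L_p$ for $p>2$ that is inherently infinite dimensional. {\em Geom. Dedicata}, 172, 2014.

\bibitem{LP} U.~Lang and C.~Plaut. Bilipschitz embeddings of metric spaces into space forms. {\em Geom. Dedicata}, 87, 2001.

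\bibitem{LNP} J.~R. Lee, A.~Naor and Y.~Peres. Trees and Markov convexity. {\em Geom. Funct. Anal.}, 18, 2009.

\bibitem{Li} S.~Li. Markov convexity and nonembeddability of the Heisenberg group. {\em Ann. Inst. Fourier}, 66, 2016.

\bibitem{NR} A.~Naor and K.~Ren. A threshold phenomenon for embeddings of Euclidean snowflakes and impossibility of dimension reduction. arXiv:2609.01079.

\bibitem{NY1} A.~Naor and R.~Young. Vertical perimeter versus horizontal perimeter. {\em Ann. of Math.}, 188, 2018.

\bibitem{NY2} A.~Naor and R.~Young. Foliated corona decompositions. {\em Acta Math.}, 229, 2022.

\bibitem{OpenAI} OpenAI. Preprint on a doubling subset of Hilbert space with no finite-dimensional bi-Lipschitz embedding, 2026.

\bibitem{Ribe} M.~Ribe. On uniformly homeomorphic normed spaces. {\em Ark. Mat.}, 14, 1976.

\bibitem{Semmes} S.~Semmes. On the nonexistence of bilipschitz parameterizations and geometric problems about $A_\infty$-weights. {\em Rev. Mat. Iberoamericana}, 12, 1996.

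\end{thebibliography}

\end{document}
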